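\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bR}{\mathbb R}
\newcommand{\var}{\varepsilon}
\newcommand{\oS}{\overline S}
\newcommand{\oth}{\overline\theta}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ch}{Ch}

\title{\bf The second term in the quantization of spaces of plurisubharmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

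\begin{document}
\maketitle

\begin{abstract}
Let $L$ be an ample line bundle over a projective manifold $X$. Plurisubharmonic metrics of finite energy on $L$ induce $L^2$ norms on $H^0(X,L^k)$. To leading order in $k$, these norms reproduce Monge--Amp\`ere energy and Lempert's rise. We determine the next order for every such metric, without any assumption of regularity or strict positivity: it is governed by Mabuchi's K--energy. This gives a two term expansion of determinantal partition functions in all dimensions, convergence of Bergman measures in relative entropy, and a two term Weyl law for the rise. We also prove that the slope of the K--energy along a geodesic ray, whenever finite, is the limit of Chow weights of finite dimensional rays that approximate it.
\end{abstract}

\section{Introduction}

Let $X$ be a connected projective manifold of dimension $n$, and $(L,h)$ a Hermitian line bundle over it whose Chern form $\omega$ is K\"ahler. We write $\cH$ for the space of K\"ahler potentials and $\cE^p$ for its completion in Darvas's metric $d_p$. The Monge--Amp\`ere measure of $u\in\cE^1$, normalized to have mass $1$, is $\mu_u$, and $\mu=\mu_0$. (Section 2 recalls these notions.) Lempert \cite{L} showed that the metric geometry of these spaces is encoded in one object, the rise $\rho[u,v]:(0,1)\to\bR$. When $u,v\in\cH$, this is the decreasing rearrangement of the velocity of the geodesic from $u$ to $v$. Its $L^p$ norm is $d_p(u,v)$, and its integral is the increment $E(v)-E(u)$ of Monge--Amp\`ere energy. Our subject is how this geometry, and the K--energy that lives on it, arise from linear algebra.

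Take $k$ so large that $L^k$ is very ample. Let $N=N_k=\dim H^0(X,L^k)$, and let $\cB_k$ be the space of positive definite Hermitian forms on $H^0(X,L^k)$. Given $H,H'\in\cB_k$, there is a basis $s_1,\dots,s_N$, orthonormal for $H$ and orthogonal for $H'$, such that
\[
H'(s_j)=e^{-k\lambda_j},\qquad\lambda_1\ge\dots\ge\lambda_N.
\]
The rise $\rho[H,H']$ is the function on $(0,1)$ equal to $\lambda_j$ on the $j$'th interval of length $1/N$. Functions $\phi$ on $X$ and forms $H$ are related by the maps
\[
\Hilb_k(\phi)(s)=\int_X|s|^2e^{-k\phi}\,d\mu,\qquad
\FS(H)=\frac1k\log\Big(\frac1N\sum_j|s_j|^2\Big)\in\cH,
\]
where $|s|$ is measured with $h^k$. Following Donaldson \cite{Do2} we put
\begin{equation}\label{LZ}
\cL_k(H)=\int_0^1\rho[\Hilb_k(0),H],\qquad Z_k(H)=k\big(E(\FS(H))-\cL_k(H)\big),
\end{equation}
and abbreviate $\cL_k(\Hilb_k(\phi))$ to $\cL_k(\phi)$. Thus $\cL_k$ is a normalized logarithmic determinant. Up to normalization, $Z_k$ is the logarithm of the norm of the Chow point of $X$ \cite{Zs}, and its minimizers are the balanced metrics. The Bergman measure of $\phi$ is the probability measure
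\[
\beta_k(\phi)=e^{k(\FS(\Hilb_k(\phi))-\phi)}\mu .
\]

To leading order these objects are well understood. For $u,v\in\cE^1$ one has $\cL_k(u)\to E(u)$, and the distances in $\cB_k$ converge to those in $\cE^1$ \cite{Be2,BBo,BF,CS,DLR}. Curvature is invisible at this order. It appears at the next one, through the functionals
\begin{equation}\label{KA}
\cK(u)=\Ent(u)-J_{\Ric}(u),\qquad \cA(u)=\tfrac12\big(\Ent(u)+J_{\Ric}(u)\big).
\end{equation}
Here $\Ent(u)=\Ent(\mu_u|\mu)\in[0,\infty]$ is relative entropy, $J_{\Ric}$ is a continuous functional on $\cE^1$ built from the Ricci form of $\omega$, and $\cK$ is Mabuchi's K--energy. If $u\in\cH$, the expansion of the Bergman kernel gives $\cL_k(u)=E(u)+\cA(u)/k+O(k^{-2})$. This is the starting point of Donaldson's approach to metrics of constant scalar curvature \cite{Do1,Do2,Do3}. But $\cH$ is not closed under the operations that the geometry calls for. Geodesics, envelopes and destabilizing rays all leave $\cH$, and then there is no kernel expansion to integrate. We show that the second term survives nonetheless.

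\begin{thm}\label{main}
Let $u\in\cE^1$. Let $\phi:X\to[-\infty,\infty)$ be a Borel function such that $\phi\ge u$ everywhere and $\phi=u$ holds $\mu_u$--almost everywhere. (For example, $\phi=u$.)

(a) We have
\[
\lim_{k\to\infty}k\big(\cL_k(\phi)-E(u)\big)=\cA(u)\in(-\infty,\infty].
\]

(b) If $\Ent(u)<\infty$, then $\Ent(\mu_u|\beta_k(\phi))\to0$. In particular, $\beta_k(\phi)\to\mu_u$ in total variation.
\end{thm}

So $\cL_k(u)-E(u)=O(1/k)$ exactly when $u$ has finite entropy. The theorem also applies to any continuous $\phi$, with $u$ its largest $\omega$--plurisubharmonic minorant. If $\mu_u$ has finite entropy, as it does when $\phi$ is smooth, then (a) expands the partition function of the associated determinantal process. With $s_j$ orthonormal for $\Hilb_k(0)$,
\begin{equation}\label{partition}
\log\frac1{N!}\int_{X^N}|\det s_i(x_j)|^2e^{-k\sum\phi(x_j)}\,d\mu^{\otimes N}=-kNE(u)-N\cA(u)+o(N).
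\end{equation}
The leading term is due to Berman and Boucksom \cite{BBo}. For $n=1$ the process is a Coulomb gas, and the term of order $N$ was found under regularity assumptions in \cite{LS,BBNY}; see \cite{Bm2} for its relation with K\"ahler geometry. For $n\ge2$ we are not aware of an earlier result of this order, even for smooth $\phi$, unless $\phi\in\cH$. For smooth $\phi$, convergence in total variation is due to Berman \cite{Bm1}.

The Chow functionals converge too, both pointwise and variationally.

\begin{thm}\label{gamma}
Let $u\in\cE^1$. If $H_k\in\cB_k$ and $\FS(H_k)\to u$ in $\cE^1$, then
\[
\liminf_{k\to\infty}2Z_k(H_k)\ge\cK(u).
\]
If $H_k=\Hilb_k(u)$, then $2Z_k(H_k)\to\cK(u)$.
\end{thm}

Berndtsson \cite{Be2} proved that for $u,v\in\cH$ the rise between $\Hilb_k(u)$ and $\Hilb_k(v)$ tends to $\rho[u,v]$. Our next result identifies the correction. We write $u\wedge v$ for the largest $\omega$--plurisubharmonic function below $u$ and $v$.

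\begin{thm}\label{weyl}
Suppose $u,v\in\cE^1$ have finite entropy. Put $\rho=\rho[u,v]$ and $\rho_k=\rho[\Hilb_k(u),\Hilb_k(v)]$. Then $\rho_k\to\rho$ a.e., and for all but countably many $\tau\in\bR$
\[
\int_0^1\min(\rho_k,\tau)=\int_0^1\min(\rho,\tau)+\frac{\cA\big(u\wedge(v-\tau)\big)-\cA(u)}k+o\Big(\frac1k\Big).
\]
\end{thm}

Finally we pass to infinity. All rays below start at $0$, respectively at $\Hilb_k(0)$. A geodesic ray $\ell:[0,\infty)\to\cE^1$ has a rise $\rho_\ell=\rho[0,\ell(1)]$ and a slope $\cK^\infty(\ell)=\lim_{t\to\infty}\cK(\ell(t))/t$. A ray $G$ in $\cB_k$ is given by an orthonormal basis $s_j$ of $G(0)$ and real numbers $\lambda_j$: the $s_j$ are orthogonal for $G(t)$, and $G(t)(s_j)=e^{-kt\lambda_j}$. Its rise and its Chow weight are
\[
\rho_G=\rho[G(0),G(1)],\qquad\Ch(G)=\lim_{t\to\infty}2Z_k(G(t))/t.
\]
Neither slope changes if a constant is added to the velocity. When the $\lambda_j$ are rational and add up to $0$, $\Ch(G)$ is a positive multiple of Mumford's weight of the Chow point for the corresponding one parameter subgroup \cite{Zs}.

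\begin{thm}\label{rays}
Let $1\le p<\infty$, and let $\ell$ be a geodesic ray in $\cE^p$ with $\cK^\infty(\ell)<\infty$. There are rays $G_k$ in $\cB_k$, for all large $k$, such that
\[
\lim_{k\to\infty}\Ch(G_k)=\cK^\infty(\ell),
\]
$\FS(G_k(t))\to\ell(t)$ in $\cE^1$ for each $t$, and $\rho_{G_k}\to\rho_\ell$ in $L^p(0,1)$. The $\rho_{G_k}$ have a common upper bound.
\end{thm}

\begin{cor}\label{stab}
In (a) and (b), $G$ ranges over the rays in $\cB_k$ with $\int_0^1\rho_G=0$.

(a) If there is a $\delta>0$ such that $\Ch(G)\ge\delta\|\rho_G\|_1$ holds for infinitely many $k$, then $c_1(L)$ contains a K\"ahler metric of constant scalar curvature.

(b) $\cK^\infty\ge0$ on all geodesic rays in $\cE^1$ if and only if there are $\var_k\to0$ such that $\Ch(G)\ge-\var_k\max\rho_G$.
\end{cor}

That rays of finite slope can be approximated by algebraic ones was proved by Li \cite{Li}; the point of Theorem \ref{rays} is that the slope is the limit of the Chow weights. Limits of Chow weights were proposed as invariants of filtrations by Sz\'ekelyhidi \cite{Sz}. Algebraic criteria for constant scalar curvature have recently been obtained by Boucksom--Jonsson (see \cite{BJ}), by Darvas--Zhang \cite{DZ} and by Trusiani \cite{T}, and Hisamoto \cite{H} studies the Calabi functional through non--Archimedean K--energy. Corollary \ref{stab} overlaps with this work, which we do not use. We include it because it takes only a few lines, and because it is phrased in terms of classical Chow stability.

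The proofs never estimate the Bergman kernel of a singular weight. Jensen's inequality shows that, for every $k$,
\begin{equation}\label{sandwich}
k\big(\cL_k(\phi)-E(u)\big)+Z_k(\Hilb_k(\phi))+\Ent(\mu_u|\beta_k(\phi))\le\Ent(u).
\end{equation}
We then bound the first two terms from below, in the limit, by $\cA(u)$ and $\cK(u)/2$. Since $\cA+\cK/2=\Ent$, there is no room left, and all three terms converge. The lower bounds come from convexity, applied at smooth metrics of twisted constant scalar curvature. These exist by the theorem of Chen and Cheng \cite{CC}.

Several ingredients have predecessors. Bounding a convex quantized functional from below at an almost critical point is Donaldson's idea \cite{Do2}; see also \cite{CS}. Twisted metrics serve as proximal points for the K--energy in Zhang's Ricci iteration \cite{Zk}. An inequality like \eqref{sandwich}, with a Monge--Amp\`ere regularization in place of the Bergman kernel, underlies \cite{DZ}. What is new here is the two lower bounds at an arbitrary point of $\cE^1$, and the fact that they exhaust \eqref{sandwich}.

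Contents. Section 2 collects the known results that we need. In section 3 we recover $\cK(u)$ from twisted metrics, and in sections 4 and 5 we prove the two lower bounds. Section 6 puts them together to prove Theorems \ref{main} and \ref{gamma}. The rise is treated in section 7, rays in section 8.

\section{Background}

We put $dd^c=i\partial\overline\partial/2\pi$, $\omega_u=\omega+dd^cu$ and $\mu_u=\omega_u^n/\int_X\omega^n$. (The normalizations in \cite{L} are different, which only rescales the graph of the rise.) If $\theta$ is a smooth closed real $(1,1)$ form and $u\in\cH$, let $\tr_u\theta=n\theta\wedge\omega_u^{n-1}/\omega_u^n$, and let $\oth$ be its $\mu_u$--mean, which does not depend on $u$. Ricci forms are normalized to represent $c_1(X)$. By $\Ric$ we mean the Ricci form of $\omega$. The scalar curvature $S_u$ is the trace of the Ricci form of $\omega_u$, and $\oS$ is its mean.

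The functionals $E$, $E_\theta$ and $\cK$ on $\cH$ vanish at $0$, and their differentials at $u$ are the measures
\[
\mu_u,\qquad(\tr_u\theta)\mu_u,\qquad-(S_u-\oS)\mu_u .
\]
We let $J_\theta=E_\theta-\oth E$. Both $J_\theta$ and $\cK$ are unchanged if a constant is added to $u$, and \eqref{KA} is the Chen--Tian formula for $\cK$.

The following facts can be found in \cite{Da1,Da2,BBEGZ,BDL}. Convergence in $\cE^1$ will always mean convergence in $d_1$. Each $u\in\cE^1$ is the limit of a decreasing sequence in $\cH$, and $e^{-cu}\in L^1(\mu)$ for all $c>0$. A decreasing sequence in $\cE^1$ on which $E$ is bounded converges in $\cE^1$. The functionals $E$, $E_\theta$, $\sup_X$ and $(u,v)\mapsto\int v\,d\mu_u$ are continuous on $\cE^1$, while $\cK$, extended by \eqref{KA}, is lower semicontinuous. We have
\begin{equation}\label{concave}
\int_X(v-u)\,d\mu_v\le E(v)-E(u)\le\int_X(v-u)\,d\mu_u .
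\end{equation}
If $u\le v$, then $d_1(u,v)=E(v)-E(u)$. Consequently
\begin{equation}\label{squeeze}
u_k\le v_k,\quad u_k\to u,\quad\limsup_kE(v_k)\le E(u)\qquad\text{imply}\qquad v_k\to u .
\end{equation}
Along geodesics $E$ is affine, $J_\theta$ is convex if $\theta\ge0$, and $\cK$ is convex \cite{BB,BDL}. If $\varphi:[0,1]\to\cE^1$ is Chen's geodesic \cite{C} from $w\in\cH$ to $u\in\cH$, then $\varphi$ is Lipschitz in $t$, and
\begin{equation}\label{speed}
E(u)-E(w)=\int_X\dot\varphi(0)\,d\mu_w,\qquad d_1(w,u)=\int_X|\dot\varphi(0)|\,d\mu_w .
\end{equation}

Next let
\[
D(u,v)=E(u)-E(v)+\int_X(v-u)\,d\mu_u\ge0,\qquad I(u,v)=D(u,v)+D(v,u).
\]
Then $I\le(n+1)D$, and $I(u,w)\le C_n\big(I(u,v)+I(v,w)\big)$. If $\sup u_j=\sup u$ and $I(u_j,u)\to0$, then $u_j\to u$. On the set $E=0$, the quantities $1+I(u,0)$ and $1+d_1(u,0)$ are comparable. Further, $|J_\theta(u)|\le C_\theta(1+I(u,0))$, and
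\begin{equation}\label{JD}
J_{\omega_v}=D(\cdot,v)+\text{const}\quad(v\in\cH),\qquad J_\omega(u)=D(u,0)\le n\big(\sup u-E(u)\big).
\end{equation}
A functional on $\cH$ is coercive if it is $\ge\delta I(\cdot,0)-C$ with some $\delta>0$. We will rely on the following theorem of Chen and Cheng \cite[Theorem 4.1]{CC}.

\begin{thm}\label{cc}
If $\theta\ge0$ and $\cK/2+J_\theta$ is coercive, then there is a $w\in\cH$ such that
\begin{equation}\label{twisted}
\tfrac12(S_w-\oS)=\tr_w\theta-\oth .
\end{equation}
\end{thm}

We turn to $\cB_k$. Its distances are $d_p(H,H')=\|\rho[H,H']\|_p$, and $\cL_k(H')-\cL_k(H)=\int_0^1\rho[H,H']$. Its geodesics are the paths with $H_t(s_j)=e^{-kt\lambda_j}$ in a common orthogonal basis, and $\cL_k$ is affine along them. If $H'\le H$, then $\FS(H')\ge\FS(H)$ and $d_1(H,H')=\cL_k(H')-\cL_k(H)$. The left side of \eqref{partition} equals $-kN\cL_k(\phi)$. So $\cL_k(\phi)$ is increasing in $\phi$ and, by H\"older's inequality, concave. Its differential at $\phi$ is $\beta_k(\phi)$.

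Darvas, Lu and Rubinstein \cite[Theorem 1.2]{DLR} prove the next result. Its last claim, see also \cite{BF}, is the case $p=1$ with $v$ a constant $\ge u$.

\begin{thm}\label{dlr}
If $u,v\in\cE^p$, then $\FS(\Hilb_k(u))\to u$ in $\cE^p$, and
\[
d_p(\Hilb_k(u),\Hilb_k(v))\to d_p(u,v).
\]
If $u\in\cE^1$, then $\cL_k(u)\to E(u)$.
\end{thm}

For smooth data we have the expansion of the Bergman kernel.

\begin{lem}\label{tyz}
If $w\in\cH$ and $f\in C^\infty(X)$, then
\begin{gather}
\frac{d\beta_k(w+f/k)}{d\mu_w}=1+\frac1k\Big(\tr_w(\Ric+dd^cf)-\oS-\frac12(S_w-\oS)\Big)+O(k^{-2}),\label{exp1}\\
k\cL_k(w+f/k)=kE(w)+\cA(w)+\int_Xf\,d\mu_w+O(1/k).\label{exp2}
\end{gather}
The error in \eqref{exp1} is measured in $C^2(X)$.
\end{lem}

\begin{proof}
Let $g=f+\log(d\mu_w/d\mu)$, so that $e^{-kw-f}\mu=e^{-kw-g}\mu_w$. By \cite[Theorems 4.1.1, 4.1.2]{MM}, the Bergman function of this weight is a constant multiple of
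\[
1+k^{-1}(S_w/2+\tr_wdd^cg)+O(k^{-2}),
\]
uniformly in smooth compact families of $w,f$. Since $\tr_wdd^cg=\tr_w(\Ric+dd^cf)-S_w$ and $\beta_k$ has mass $1$, \eqref{exp1} follows. To obtain \eqref{exp2}, integrate \eqref{exp1} along $tw$ and then along $w+tf/k$, $0\le t\le1$, and note that $\cA=\cK/2+J_{\Ric}$.
\end{proof}

The last tool is Berndtsson's positivity theorem, in the form of a maximum principle; compare \cite{DLR}.

\begin{lem}\label{bern}
Let $0\le\Lambda<k$ and $f\in C^\infty(X)$ satisfy $\theta=\Ric+\Lambda\omega+dd^cf\ge0$. Let $\varphi:[a,b]\to\cE^1$ be a geodesic, and
\[
H_t=\Hilb_k\Big(\frac{(k-\Lambda)\varphi(t)+f}k\Big).
\]
If $G(t)$ is the geodesic in $\cB_k$ that agrees with $H_t$ at $t=a,b$, then $G(t)\le H_t$ on $[a,b]$. In particular, $\cL_k(H_t)$ is convex in $t$.
\end{lem}

\begin{proof}
Suppose first that $\varphi$ is a smooth subgeodesic instead, and let $\Phi(s,x)=\varphi(\text{Re}\,s)(x)$. View sections of $L^k$ as $L^k\otimes K_X^{-1}$--valued $n$--forms. The metric induced on $L^k\otimes K_X^{-1}$ has Chern form $(k-\Lambda)(\omega+dd^c\Phi)+\theta\ge0$ on the product of a strip with $X$. By \cite[Theorem 1.2]{Be1}, the norms dual to $H_{\text{Re}\,s}$ of holomorphic sections are log--subharmonic. Every covector at $s=t$ extends to a bounded holomorphic section whose $G$--dual norm is constant. The three lines theorem then gives $H_t^*\le G(t)^*$, that is, $G(t)\le H_t$.

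Geodesics with endpoints in $\cH$ are uniform limits of smooth subgeodesics \cite{C}, and general geodesics in $\cE^1$ are decreasing limits of the former. The inequality passes to both limits.
\end{proof}

\section{K--energy and twisted metrics}

Fix $\lambda_0>0$ such that
\[
\theta_0=\Ric+\lambda_0\omega>0 .
\]
If $\theta\ge0$, a solution $w$ of \eqref{twisted} is a critical point of the convex functional $\cK/2+J_\theta$, and so provides a lower bound for it. The next lemma says that such bounds determine $\cK$ at every point of $\cE^1$, however singular.

\begin{lem}\label{support}
Let $u\in\cE^1$ and let $c<\cK(u)/2$ be a real number. There are $\lambda>0$ and $v,w\in\cH$ such that $w$ solves \eqref{twisted} with $\theta=\theta_0+\lambda\omega_v$, and
\begin{equation}\label{supp}
\tfrac12\cK(w)+J_\theta(w)-J_\theta(u)>c .
\end{equation}
\end{lem}

\begin{proof}
Choose $v_j\in\cH$ converging to $u$ so fast that $jD(u,v_j)\to0$. The numbers $I(v_j,0)$ are bounded. Since $\Ent\ge0$, the estimates of section 2 give constants $C,C_1$, independent of $j$, such that for all $w\in\cH$
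\begin{equation}\label{lower}
\tfrac12\cK(w)+J_{\theta_0}(w)\ge-C\big(1+I(w,0)\big)\ge-C_1\big(1+D(w,v_j)\big).
\end{equation}
Let $\theta_j=\theta_0+j\omega_{v_j}$. By \eqref{JD} and \eqref{lower}, $\cK/2+J_{\theta_j}$ is coercive when $j>C_1$. Theorem \ref{cc} provides a corresponding solution $w_j$, which we normalize by $\sup w_j=\sup u$. With these choices the left side of \eqref{supp} is
\[
q_j=\tfrac12\cK(w_j)+J_{\theta_0}(w_j)-J_{\theta_0}(u)+jD(w_j,v_j)-jD(u,v_j).
\]
Suppose $q_j\le c$ for all large $j$. Then $(j-C_1)D(w_j,v_j)$ is bounded above by \eqref{lower}. Hence $I(w_j,v_j)\to0$, then $I(w_j,u)\to0$, and so $w_j\to u$. As $\cK$ is lower semicontinuous and $J_{\theta_0}$ is continuous, $\liminf q_j\ge\cK(u)/2>c$, a contradiction.
\end{proof}

\section{Determinants}

In this section we bound $\cL_k(u)$ from below. We first need to know how it reacts to a perturbation of size $1/k$, when the perturbation is as singular as $u$ itself.

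\begin{lem}\label{variation}
Let $u\in\cE^1$, $\Lambda>0$, and $f\in C^\infty(X)$ with $\Lambda\omega+dd^cf\ge0$. If $g=f-\Lambda u$, then
\[
\lim_{k\to\infty}k\big(\cL_k(u+g/k)-\cL_k(u)\big)=\int_Xg\,d\mu_u .
\]
\end{lem}

Here and below $u+tg$ stands for $(1-t\Lambda)u+tf$.

\begin{proof}
Let $u_j\in\cH$ decrease to $u$. After adding a constant to $f$ we can assume that $g_j=f-\Lambda u_j\ge0$ for all $j$. If $1/k<\var<1/\Lambda$, concavity of $\cL_k$ gives
\begin{equation}\label{slopes}
\frac{\cL_k(u+\var g)-\cL_k(u)}\var\le k\big(\cL_k(u+g/k)-\cL_k(u)\big)\le\frac{\cL_k(u)-\cL_k(u-\var g)}\var .
\end{equation}
The function $u+\var g$ is in $\cE^1$, and $\omega_{u+\var g}\ge(1-\var\Lambda)\omega_u$. By Theorem \ref{dlr} and \eqref{concave}, the left side of \eqref{slopes} tends to
\[
\frac{E(u+\var g)-E(u)}\var\ge\int_Xg\,d\mu_{u+\var g}\ge(1-\var\Lambda)^n\int_Xg\,d\mu_u .
\]

To treat the right side, let $p_j$ be the largest $\omega$--plurisubharmonic function below the smooth function $u_j-\var g_j$. According to Berman \cite[Theorem 3.4]{Bm1}, $\omega_{p_j}^n$ is the restriction of $(\omega_{u_j}-\var dd^cg_j)^n$ to the contact set $(p_j=u_j-\var g_j)$. On this set
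\[
0\le\omega_{u_j}-\var dd^cg_j=(1+\var\Lambda)\omega_{u_j}-\var(\Lambda\omega+dd^cf)\le(1+\var\Lambda)\omega_{u_j}.
\]
Therefore, by \eqref{concave},
\[
E(u_j)-E(p_j)\le\int_X(u_j-p_j)\,d\mu_{p_j}=\var\int_Xg_j\,d\mu_{p_j}\le\var(1+\var\Lambda)^n\int_Xg_j\,d\mu_{u_j}.
\]
It follows that the $p_j$ decrease to a $p\in\cE^1$ with $p\le u-\var g$, and
\[
E(u)-E(p)\le\var(1+\var\Lambda)^n\int_Xg\,d\mu_u .
\]
Since $\cL_k(u-\var g)\ge\cL_k(p)\to E(p)$, the upper limit of the right side of \eqref{slopes} is at most $(1+\var\Lambda)^n\int g\,d\mu_u$. Now let $\var\to0$.
\end{proof}

\begin{prop}\label{lowerA}
If $u\in\cE^1$, then $\liminf_kk\big(\cL_k(u)-E(u)\big)\ge\cA(u)$.
\end{prop}

\begin{proof}
Given $c<\cK(u)/2$, take $\lambda,v,w,\theta$ from Lemma \ref{support}. Put $\Lambda=\lambda_0+\lambda$ and $f=\lambda v$. Then $\Lambda\omega+dd^cf>0$ and $\theta=\Ric+\Lambda\omega+dd^cf$. For $k>\Lambda$ define on $\cE^1$
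\[
F_k(y)=k\cL_k\Big(y+\frac{f-\Lambda y}k\Big)-(k-\Lambda)E(y),\qquad
T(y)=\int_X(f-\Lambda y)\,d\mu_y+\Lambda E(y).
\]
By Lemma \ref{bern}, $F_k$ is convex along geodesics. Since $T$ differs from $\lambda_0D(\cdot,0)+\lambda D(\cdot,v)$ by a constant, \eqref{JD} shows that
\begin{equation}\label{T}
T=J_\theta-J_{\Ric}+\text{const}.
\end{equation}

The potential $w$ is almost critical for $F_k$. Indeed,
\[
\tr_w\big(\Ric+dd^c(f-\Lambda w)\big)-\oS=\tr_w\theta-\oth ,
\]
so that by \eqref{twisted} and \eqref{exp1} the measure $\beta=\beta_k\big(w+(f-\Lambda w)/k\big)$ equals $(1+O(k^{-2}))\mu_w$. Let $y\in\cH$, and let $\varphi$ be the geodesic from $w$ to $y$. Convexity and \eqref{speed} give
\[
F_k(y)-F_k(w)\ge(k-\Lambda)\int_X\dot\varphi(0)\,(d\beta-d\mu_w)\ge-\frac Ck\,d_1(w,y),
\]
where $C$ does not depend on $k$ or $y$. We let $y$ decrease to $u$, and conclude that $F_k(u)\ge F_k(w)-o(1)$.

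Now $F_k(w)\to\cA(w)+T(w)$ by \eqref{exp2}, while Lemma \ref{variation} says that
\[
F_k(u)=k\big(\cL_k(u)-E(u)\big)+T(u)+o(1).
\]
Hence, using $\cA=\cK/2+J_{\Ric}$, \eqref{T} and \eqref{supp},
\begin{align*}
\liminf_{k\to\infty}k\big(\cL_k(u)-E(u)\big)&\ge\cA(w)+T(w)-T(u)\\
&=\tfrac12\cK(w)+J_\theta(w)-J_\theta(u)+J_{\Ric}(u)>c+J_{\Ric}(u).
\end{align*}
It remains to let $c$ increase to $\cK(u)/2$.
\end{proof}

\section{Chow functionals}

The same twisted metrics bound $Z_k$ from below.

\begin{lem}\label{tangent}
Let $w\in\cH$, let $\theta\ge0$ be a smooth closed $(1,1)$ form, and put
\[
W_k(s)=\int_X|s|^2e^{-kw}\,d\mu_w,\qquad r=\tr_w\theta-\oth-\tfrac12(S_w-\oS).
\]
Then $\FS(W_k)\to w$ in $C^2(X)$, and $Z_k(W_k)\to\cK(w)/2$. For large $k$ the functional $Y_k=Z_k+J_\theta\circ\FS$ is convex along geodesics in $\cB_k$, and
\begin{equation}\label{tan}
Y_k(H)\ge Y_k(W_k)-\Big(\max_X|r|+\frac Ck\Big)\,d_1(W_k,H),\qquad H\in\cB_k,
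\end{equation}
with $C$ depending only on $w$ and $\theta$.
\end{lem}

\begin{proof}
We have $W_k=\Hilb_k(w+f/k)$ with $f=-\log(d\mu_w/d\mu)$, and $\tr_w(\Ric+dd^cf)=S_w$. If $s_j$ is an orthonormal basis of $W_k$, then \eqref{exp1} reads
\[
b:=\frac1N\sum_j|s_j|^2e^{-kw}=1+\frac{S_w-\oS}{2k}+O(k^{-2}).
\]
Thus $w_k=\FS(W_k)=w+k^{-1}\log b=w+O(k^{-2})$ in $C^2(X)$. By \eqref{exp2},
\[
k\cL_k(W_k)=kE(w)+\cA(w)-\Ent(w)+O(1/k),
\]
and so $Z_k(W_k)\to\Ent(w)-\cA(w)=\cK(w)/2$.

If $H_t$ is a geodesic, then $\FS(H_t)$ is a smooth subgeodesic, along which $E$ and $E_\theta$ are convex. Hence
\[
Y_k=\big((k-\oth)E+E_\theta\big)\circ\FS-k\cL_k
\]
is convex as soon as $k\ge\oth$. Now let $H_0=W_k$ and $H_1=H$, and choose the $s_j$ so that they are orthogonal for $H_t$, with $H_t(s_j)=e^{-kt\lambda_j}$. At $t=0$
\[
\frac d{dt}\FS(H_t)=\frac1{Nb}\sum_j\lambda_j|s_j|^2e^{-kw},\qquad\frac d{dt}\,k\cL_k(H_t)=\frac kN\sum_j\lambda_j .
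\]
The differential of $kE+J_\theta$ at $w_k$ is
\[
(k+\tr_{w_k}\theta-\oth)\mu_{w_k}=b\,\big(k+r+O(1/k)\big)\mu_w .
\]
Since the measures $|s_j|^2e^{-kw}\mu_w$ have mass $1$, we find that at $t=0$
\[
\frac d{dt}Y_k(H_t)=\frac1N\sum_j\lambda_j\int_X\big(r+O(1/k)\big)|s_j|^2e^{-kw}\,d\mu_w .
\]
As $d_1(W_k,H)=\sum|\lambda_j|/N$, convexity gives \eqref{tan}.
\end{proof}

\begin{prop}\label{lowerZ}
If $H_k\in\cB_k$ and $u_k=\FS(H_k)\to u$ in $\cE^1$, then $\liminf_kZ_k(H_k)\ge\cK(u)/2$. The same holds if $k$ runs through a subsequence.
\end{prop}

\begin{proof}
We can assume that $Z_k(H_k)$ is bounded above. First we show that $d_1(\Hilb_k(0),H_k)$ is bounded. Choose $M$ with $u_k\le M$. Any section satisfies $|s|^2\le Ne^{ku_k}H_k(s)$, and so
\[
H'_k:=N^{-1}e^{-kM}\Hilb_k(0)\le H_k .
\]
The distance from $H_k'$ to $\Hilb_k(0)$ is bounded, and so is
\[
d_1(H_k',H_k)=\cL_k(H_k')-\cL_k(H_k)=M+\frac{\log N}k-E(u_k)+\frac{Z_k(H_k)}k .
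\]

Given $c<\cK(u)/2$, take $w$ and $\theta$ from Lemma \ref{support}. Then $r=0$ in Lemma \ref{tangent}. Since $d_1(W_k,\Hilb_k(0))$ is bounded, \eqref{tan} gives
\[
Z_k(H_k)+J_\theta(u_k)\ge\tfrac12\cK(w)+J_\theta(w)-o(1).
\]
As $J_\theta(u_k)\to J_\theta(u)$, \eqref{supp} implies $\liminf Z_k(H_k)>c$.
\end{proof}

\section{The second term}

Here is the upper bound, in the generality that section 8 will need.

\begin{lem}\label{jensen}
Let $u\in\cE^1$ have finite entropy. Let $\phi:X\to[-\infty,\infty)$ be a Borel function with $e^{-k\phi}\in L^1(\mu)$ and $\phi\in L^1(\mu_u)$. Then
\[
k\big(E(\FS(\Hilb_k(\phi)))-E(u)\big)+\Ent(\mu_u|\beta_k(\phi))\le\Ent(u)+k\int_X(\phi-u)\,d\mu_u .
\]
\end{lem}

\begin{proof}
Write $y=\FS(\Hilb_k(\phi))$ and $\beta=\beta_k(\phi)$, so that $k(y-\phi)=\log(d\beta/d\mu)$. By \eqref{concave},
\[
k\big(E(y)-E(u)\big)\le\int_X\log\frac{d\beta}{d\mu}\,d\mu_u+k\int_X(\phi-u)\,d\mu_u .
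\]
The first integral on the right equals $\Ent(\mu_u|\mu)-\Ent(\mu_u|\beta)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{gamma}]
With $u,\phi$ as in Theorem \ref{main}, put
\[
a_k=k\big(\cL_k(\phi)-E(u)\big),\qquad z_k=Z_k(\Hilb_k(\phi)),\qquad e_k=\Ent(\mu_u|\beta_k(\phi)).
\]
Since $\cL_k(\phi)\ge\cL_k(u)$, Proposition \ref{lowerA} gives $\liminf a_k\ge\cA(u)$. The first claim of Theorem \ref{gamma} is Proposition \ref{lowerZ}. If $\Ent(u)=\infty$, these two facts and Theorem \ref{dlr} prove both theorems.

Suppose $\Ent(u)<\infty$, and let $y_k=\FS(\Hilb_k(\phi))$. By \eqref{LZ}, $a_k+z_k=k(E(y_k)-E(u))$. So Lemma \ref{jensen} says that
\begin{equation}\label{sum}
a_k+z_k+e_k\le\Ent(u)=\cA(u)+\tfrac12\cK(u).
\end{equation}
Relative entropy is nonnegative, whence $\limsup E(y_k)\le E(u)$. On the other hand, $y_k\ge\FS(\Hilb_k(u))$, which tends to $u$. By \eqref{squeeze} $y_k\to u$, and by Proposition \ref{lowerZ} $\liminf z_k\ge\cK(u)/2$. Comparing the three lower bounds with \eqref{sum}, we obtain
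\[
a_k\to\cA(u),\qquad z_k\to\tfrac12\cK(u),\qquad e_k\to0 .
\]
Convergence in total variation follows from Pinsker's inequality.
\end{proof}

If $\phi$ is continuous and $u$ is its largest $\omega$--plurisubharmonic minorant, then $\mu_u$ is carried by the set $(u=\phi)$. If $\phi$ is smooth, $\mu_u$ has bounded density \cite{Bm1}. This justifies \eqref{partition}.

\section{The rise}

\begin{proof}[Proof of Theorem \ref{weyl}]
Fix $\tau\in\bR$, and let $\phi=\min(u,v-\tau)$ and $p=u\wedge(v-\tau)$. Then $p\in\cE^1$ \cite{Da2}, and
\[
\mu_p\le1_{(p=u)}\,\mu_u+1_{(p=v-\tau)}\,\mu_v
\]
by \cite[Lemma 3.7]{DDL}. So $p$ has finite entropy, and Theorem \ref{main} applies to the pair $p,\phi$. By \cite[Theorem 5.5, Lemma 5.10]{L}, $\rho[u,p]=\min(\rho-\tau,0)$. Therefore
\begin{equation}\label{w1}
\cL_k(\phi)-\cL_k(u)=\int_0^1\min(\rho-\tau,0)+\frac{\cA(p)-\cA(u)}k+o\Big(\frac1k\Big).
\end{equation}

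We compare $\Hilb_k(\phi)$ with $\Sigma=\Hilb_k(u)+\Hilb_k(v-\tau)$. Diagonalizing the two summands simultaneously, we find
\begin{equation}\label{w2}
\cL_k(\Sigma)-\cL_k(u)=\int_0^1\min(\rho_k-\tau,0)-\frac{\delta_k}k,\qquad
\delta_k=\int_0^1\log\big(1+e^{-k|\rho_k-\tau|}\big).
\end{equation}
On the other hand,
\[
\Sigma(s)=\int_X|s|^2e^{-k\phi}\big(1+e^{-k|v-u-\tau|}\big)\,d\mu .
\]
The inequality between arithmetic and geometric means, applied to the eigenvalues of $\Sigma$ relative to $\Hilb_k(\phi)$, gives
\begin{equation}\label{w3}
0\le k\big(\cL_k(\phi)-\cL_k(\Sigma)\big)\le\delta'_k:=\log\int_X\big(1+e^{-k|v-u-\tau|}\big)\,d\beta_k(\phi).
\end{equation}

Both $\delta_k$ and $\delta_k'$ lie in $[0,\log2]$. Hence \eqref{w1}--\eqref{w3} imply that $\int\min(\rho_k,\tau)\to\int\min(\rho,\tau)$ for every $\tau$. Differentiating these concave functions of $\tau$, we see that the distribution of $\rho_k$ tends weakly to that of $\rho$. As the functions decrease, $\rho_k\to\rho$ a.e.

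For all but countably many $\tau$, the set $(\rho=\tau)$ has Lebesgue measure $0$, and the set $(v-u=\tau)$ has $\mu_u+\mu_v$ measure $0$. For such $\tau$, dominated convergence gives $\delta_k\to0$. Also $\delta'_k\to0$, because $\beta_k(\phi)\to\mu_p\le\mu_u+\mu_v$ in total variation. The theorem now follows from \eqref{w1}--\eqref{w3}.
\end{proof}

\section{Rays and Chow weights}

Limits in $k$ and in $t$ do not commute in general. However, pointwise convergence of convex functions does bound their slopes at infinity from below. Since Lemma \ref{jensen} holds for each fixed $k$, we can repeat the argument of section 6 with slopes.

\begin{proof}[Proof of Theorem \ref{rays}]
Write $\ell_t=\ell(t)$ and $\kappa=\cK^\infty(\ell)$. By convexity $\cK(\ell_t)\le\kappa t$, so each $\ell_t$ has finite entropy. The function $\sup_X\ell_t$ is convex, vanishes at $0$, and grows at most linearly. If we subtract a multiple of $t$ from $\ell_t$, and later add the same constant to the $\lambda_j$, we can arrange that $\ell_t\le0$.

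\emph{The construction.} For $k>\lambda_0$ let
\[
H_t=\Hilb_k\big((1-\lambda_0/k)\ell_t\big),\qquad\text{so that}\qquad H_0\le H_t\le\Hilb_k(\ell_t).
\]
Let $G^T:[0,T]\to\cB_k$ be the geodesic from $H_0$ to $H_T$. By Lemma \ref{bern}, with $\Lambda=\lambda_0$ and $f=0$, we have $H_0\le G^T(t)\le H_t$. Hence along some sequence $T\to\infty$ the $G^T$ converge to a ray $G_k$, and
\begin{equation}\label{r1}
\Hilb_k(0)\le G_k(t)\le\Hilb_k(\ell_t).
\end{equation}
In particular $\rho_{G_k}\le0$, and $\|\rho_{G_k}\|_1\le-\cL_k(\ell_1)$ is bounded in $k$.

\emph{The upper bound.} By Lemma \ref{bern} again, the function
\[
F_k(t)=k\cL_k(H_t)-(k-\lambda_0)E(\ell_t)
\]
is convex, and $F_k(0)=0$. Its slope $\alpha_k=\lim_{t\to\infty}F_k(t)/t$ is finite because $\cL_k(H_t)\le0$. As $\cL_k$ is affine along $G^T$,
\begin{equation}\label{r2}
\cL_k(G_k(t))=\Big(1-\frac{\lambda_0}k\Big)E(\ell_t)+\frac{\alpha_kt}k .
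\end{equation}
Theorem \ref{main} and Lemma \ref{variation} show that for each $t$
\[
\lim_{k\to\infty}F_k(t)=F(t):=\cA(\ell_t)+\lambda_0D(\ell_t,0)=\tfrac12\cK(\ell_t)+J_{\theta_0}(\ell_t).
\]
This convex function has a finite slope $\alpha$. Since $\alpha_k\ge F_k(t)/t$ for every $t$,
\begin{equation}\label{r3}
\liminf_{k\to\infty}\alpha_k\ge\alpha .
\end{equation}
Lemma \ref{jensen}, with $u=\ell_T$ and $\phi=(1-\lambda_0/k)\ell_T$, gives
\[
Z_k(H_T)+F_k(T)\le\Ent(\ell_T)+\lambda_0D(\ell_T,0)=\tfrac12\cK(\ell_T)+F(T).
\]
So $\limsup_{T\to\infty}Z_k(H_T)/T\le\kappa/2+\alpha-\alpha_k$. But $Z_k$ is convex along $G^T$, and in the limit we obtain
\begin{equation}\label{r4}
Z_k(G_k(t))\le Z_k(H_0)+t\big(\kappa/2+\alpha-\alpha_k\big).
\end{equation}
Together with \eqref{r3} this proves $\limsup_k\Ch(G_k)\le\kappa$.

\emph{Convergence of the rays.} Lemma \ref{tangent}, with $w=0$ and $\theta=0$, shows that $Z_k(H_0)\to0$, and that $Z_k(G_k(1))\ge-C(1+\|\rho_{G_k}\|_1)$ is bounded below. By \eqref{r3} and \eqref{r4} it follows that $\alpha_k$ is bounded. Therefore \eqref{r2} gives $\cL_k(G_k(t))\to E(\ell_t)$, and \eqref{r4} gives
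\[
E(\FS(G_k(t)))=\cL_k(G_k(t))+Z_k(G_k(t))/k\le E(\ell_t)+o(1).
\]
By \eqref{r1}, $\FS(G_k(t))\ge\FS(\Hilb_k(\ell_t))$, which tends to $\ell_t$. So $\FS(G_k(t))\to\ell_t$ by \eqref{squeeze}.

\emph{The lower bound.} Convexity of $Z_k$ and Proposition \ref{lowerZ} now give, for every $t>0$,
\[
\liminf_{k\to\infty}\Ch(G_k)\ge\liminf_{k\to\infty}\frac{2Z_k(G_k(t))-2Z_k(H_0)}t\ge\frac{\cK(\ell_t)}t .
\]
Letting $t\to\infty$ we conclude that $\Ch(G_k)\to\kappa$.

\emph{The rise.} Let $\sigma_k=\rho[\Hilb_k(0),\Hilb_k(\ell_1)]$. By Theorem \ref{weyl}, $\sigma_k\to\rho_\ell$ a.e. By Theorem \ref{dlr} the $L^p$ norms converge, so that $\sigma_k\to\rho_\ell$ in $L^p$. The minimax principle and \eqref{r1} imply $\sigma_k\le\rho_{G_k}\le0$, and
\[
\int_0^1(\rho_{G_k}-\sigma_k)=\cL_k(G_k(1))-\cL_k(\ell_1)\to0 .
\]
Thus $\rho_{G_k}\to\rho_\ell$ in measure. The $|\rho_{G_k}|^p\le|\sigma_k|^p$ are uniformly integrable, and so the convergence is in $L^p$.
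\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
We use a standard consequence of convexity and of the compactness of sets of bounded entropy, see \cite{BBJ,CC}. If $\theta\ge0$ and $\cK/2+J_\theta$ is not coercive, then there is a nonconstant geodesic ray $\ell$ in $\cE^1$ along which $E=0$ and $\cK/2+J_\theta\le0$.

(a) Suppose $\cK$ is not coercive, and let $\ell$ be such a ray for $\theta=0$. Take $G_k$ from Theorem \ref{rays}. Since $\int\rho_{G_k}\to\int\rho_\ell=0$, we can subtract from $\rho_{G_k}$ its mean without changing $\Ch(G_k)$ or the limit of $\|\rho_{G_k}\|_1$. The hypothesis then gives $\cK^\infty(\ell)\ge\delta\|\rho_\ell\|_1>0$, a contradiction. Hence $\cK$ is coercive, and Theorem \ref{cc} applies with $\theta=0$.

(b) Suppose the $\var_k$ exist, and let $\ell$ be a ray of finite slope. Take $G_k$ from Theorem \ref{rays} and subtract the means. The maxima of the rises stay bounded, and so $\cK^\infty(\ell)=\lim\Ch(G_k)\ge0$.

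Conversely, suppose $\cK^\infty\ge0$, and fix $\var>0$. Along a nonconstant ray with $E=0$, the functional $J_\omega$ has positive slope. Therefore $\cK/2+J_{\var\omega}$ is coercive, and \eqref{twisted} has a solution $w$ with $\theta=\var\omega$. Let $G$ be a ray in $\cB_k$ with $\int\rho_G=0$, and let $m=\max\rho_G$. Then $\|\rho_G\|_1\le2m$, and as $t\to\infty$
\[
\sup_X\FS(G(t))\le mt+O(1),\qquad E(\FS(G(t)))=Z_k(G(t))/k .
\]
We put $H=G(t)$ in \eqref{tan}, where now $r=0$, estimate $J_\omega$ by \eqref{JD}, divide by $t$, and let $t\to\infty$. The result is
\[
\frac12\Big(1-\frac{n\var}k\Big)\Ch(G)\ge-\Big(n\var+\frac{2C}k\Big)m .
\]
So $\Ch(G)\ge-3n\var m$ once $k$ exceeds a bound that depends only on $\var$. This proves (b).
\end{proof}

One point remains open. We do not know whether the potentials $\FS(H_k)$ must have a subsequence convergent in $\cE^1$ when $d_1(\Hilb_k(0),H_k)$ and $Z_k(H_k)$ are bounded. This would be the quantized form of the compactness of sets of bounded entropy. For lack of it, we claim no converse to Corollary \ref{stab}a.

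\end{document}
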